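\documentclass{article}
\usepackage{times,amsmath,amssymb,amsthm,fullpage}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\crn}{\operatorname{cr}}
\newcommand{\ocr}{\operatorname{ocr}}
\newcommand{\pcr}{\operatorname{pcr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ex}{\mathbb E}
\newcommand{\F}{\mathbb F_2}
\newcommand{\ip}[1]{\langle #1\rangle}
\renewcommand{\labelenumi}{(\arabic{enumi})}

\begin{document}
\title{\large\bfseries Crossing Numbers, Odd Crossings, and the Limits of Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A drawing of a graph in which $k$ pairs of edges cross an odd number of times can be turned, in randomized polynomial time, into a drawing with $k(\log k)^{O(1)}$ crossings. We also deduce from the recently proved hardness of Min-UnCut that the crossing number has no constant-factor approximation unless $\mathrm P=\mathrm{NP}$. This holds even for edge-weighted graphs of maximum degree $3$, for which our algorithm achieves a polylogarithmic factor.
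\end{abstract}

\section{Introduction}
Hanani and Tutte \cite{tut} proved that a graph is planar if it can be drawn so that any two edges cross an even number of times. Pach and T\'oth \cite{pt} asked how well parity measures non-planarity. The \emph{odd crossing number} $\ocr(G)$ is the least number of pairs of edges that cross oddly in a drawing of $G$. It is at most the \emph{pair crossing number} $\pcr(G)$, which counts the pairs that cross at all, and this is at most the \emph{crossing number} $\crn(G)$. Pach and T\'oth proved $\crn(G)\le2\ocr(G)^2$, and the two numbers can differ \cite{pss08}. For the pair crossing number, a series of papers has reached $\crn(G)=O(\pcr(G)^{3/2})$ \cite{kt,sol}. We reduce both gaps to a polylogarithmic factor, for graphs of arbitrary degree.

\begin{theo}\label{theo:odd}
Given a drawing of a graph in which at most $k\ge2$ pairs of edges cross oddly, a drawing with $O(k\log^{O(1)}k)$ crossings can be computed in expected polynomial time. It has the same rotation system, and every edge that crossed all other edges evenly is now uncrossed.
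\end{theo}

The proof also bears on the complexity of the crossing number. Grohe \cite{gro} showed that $\crn(G)\le k$ can be decided in time $f(k)n^2$, and this has been improved to $2^{O(k\log k)}n$ \cite{lok}. For large $k$ one has to approximate. Cabello \cite{cab} excluded factors close to $1$. Chuzhoy and Tan \cite{ct} achieved the factor $2^{O((\log n)^{7/8}\log\log n)}\Delta^{O(1)}$, where $\Delta$ is the maximum degree. These results leave open whether a constant factor is possible. In the following, edge weights are positive integers given in unary, and a crossing costs the product of the two weights.

\begin{theo}\label{theo:hard}
Approximating the crossing number within any constant factor is NP-hard, both for simple unweighted graphs and for edge-weighted graphs of maximum degree $3$.
\end{theo}

Our reduction is short; the depth of Theorem~\ref{theo:hard} lies in the preprint \cite{oai}, on which nothing else in this paper depends. In the other direction, our algorithm does not need to see a drawing. It suffices that the order of the edges around each vertex is known up to reversals in a given tree; we call this a \emph{constraint system}.

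\begin{theo}\label{theo:approx}
For a graph with $m$ edges and a constraint system, the least number of crossings in an admissible drawing can be approximated within a factor $(\log m)^{O(1)}$ in randomized polynomial time. In particular, this holds for edge-weighted graphs of maximum degree $3$ and total weight $m$.
\end{theo}

Chuzhoy, Mahabadi, and Tan \cite[Theorem 1.3]{cmt} reduce the crossing number problem to the case of cyclic orders prescribed up to reversal, losing a factor $(\Delta\log n)^{O(1)}$. So this factor is achievable for all graphs. We have not been able to remove the dependence on $\Delta$.

Several ingredients of our algorithm come from Chuzhoy and Tan \cite{ct}. They order the edges leaving a well-linked cluster by means of a random routing inside it, check the order against a routing outside, distinguish clusters that have a routing of small second moment from clusters that force many crossings, and use Gomory--Hu trees. Their losses multiply over the levels of a recursion. We make the losses add up. To this end we replace drawings by a bilinear form over $\F$, and we compare every piece of a decomposition directly with the input graph. Each error term then involves an edge of the piece, or a path whose length can be amortized. To obtain a decomposition of small depth, we allow pieces that are drawn in an annulus.

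We make no attempt to optimize the exponent of the logarithm, which is large.

\section{Preliminaries}
Graphs may have parallel edges. Loops occur only in auxiliary graphs. For vertex sets $U,W$, we write $E(U)$ for the set of edges inside $U$, $\delta(U)$ for the set of edges leaving $U$, and $e(U,W)$ for the number of edges between $U$ and $W$. For an edge set $F$, $\deg_F(U)$ is the number of ends of edges of $F$ in $U$, and $\vol:=\deg_E$. Contracting a vertex set deletes the edges inside it. Contracting an edge or a tree keeps the resulting loops.

We let $m\ge4$ bound the number of edges and put $\Lambda:=\log_2m$. We write $x\lesssim y$ if $x\le\Lambda^cy$ for an absolute constant $c$.

\subsection{Drawings and Rotation Systems}
Drawings are in general position, and two edges may cross several times. Self-crossings can be removed without changing anything near the vertices, so we tolerate them. A \emph{rotation system} $\rho$ assigns to every vertex $v$ a cyclic order $\rho(v)$ of the edge ends at $v$. Every drawing determines one.

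A \emph{constraint system} assigns to every vertex $v$ a tree whose leaves are the edge ends at $v$. Every inner node carries a cyclic order of its incident edges and is either \emph{fixed} or \emph{reversible}. Each choice of orientations for the reversible nodes induces a cyclic order on the leaves. The rotation systems obtained in this way, and their drawings, are \emph{admissible}.

\subsection{The Intersection Form}
Vectors and matrices are over $\F$. We identify sets with their indicator vectors and put $x(A):=\sum_{a\in A}x(a)$. A \emph{cycle} is an edge set with all degrees even. Let $\|x\|$ be the size of the support of $x$. A matrix $\lambda$ is \emph{alternating} if it is symmetric with zero diagonal. We then view it as a set of $\|\lambda\|$ unordered pairs and write $\lambda(x,y):=x^T\lambda y$. Let $x\wedge y:=xy^T+yx^T$, so that $\|x\wedge y\|\le\|x\|\|y\|$. For a matrix $\Phi$ with rows $\Phi_g$ we let
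\[
\Phi^*\lambda:=\Phi^T\lambda\Phi=\sum_{\{g,h\}\in\lambda}\Phi_g\wedge\Phi_h .
\]
For a cyclic order $\pi$ on a set and subsets $x,y$ of even size, put $\ip{x,y}_\pi:=\sum_{a<b}x(a)y(b)$. This does not depend on where $\pi$ is cut into a linear order. For two disjoint pairs it is $1$ exactly if they interleave. Reversing $\pi$ adds $\sum_ax(a)y(a)$. Vectors on larger sets are tacitly restricted to the ground set of $\pi$. The \emph{intersection form} of $\rho$ is defined on cycles by
\[
\omega_\rho(z,z'):=\sum_v\ip{z,z'}_{\rho(v)}+\sum_ez(e)z'(e).
\]
An alternating matrix $\lambda$ on the edges \emph{represents} $\omega_\rho$ if $\lambda(z,z')=\omega_\rho(z,z')$ for all cycles $z,z'$. Its restriction to a subgraph then represents the form of that subgraph. The following facts are essentially classical.

\begin{lem}\label{lem:form}
\begin{enumerate}
\item The pairs of edges that cross oddly in a drawing with rotation system $\rho$ represent $\omega_\rho$.
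\item Let $e$ join two distinct vertices with cyclic orders $(A,e)$ and $(e,B)$. If $z,z'$ are even at both, then
$\ip{z,z'}_{(A,e)}+\ip{z,z'}_{(e,B)}+z(e)z'(e)=\ip{z,z'}_{(A,B)}$.
Thus contracting $e$ preserves the form.
\item Let $Q$ be a spanning tree with fundamental cycles $z_e$. There is a drawing with rotation system $\rho$ in which $Q$ is uncrossed and any two other edges $e,f$ cross once if $\omega_\rho(z_e,z_f)=1$, and not at all otherwise. We call it the \emph{$Q$-drawing}.
\item Let $\lambda$ represent $\omega_\rho$. Map the vertices of $K_5$ to vertices and its edges $e$ to paths $P_e$ between them, such that disjoint edges receive vertex-disjoint paths. Then $\lambda(P_e,P_f)=1$ for some disjoint $e,f$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Push $z'$ slightly to the left of each edge, for some orientation of the edges. In a small disk around $v$, join the ends of $z$ in pairs, and likewise those of $z'$. Modulo $2$, the number of crossings between $z$ and $z'$ in this disk is $\ip{z,z'}_{\rho(v)}$ plus the number of common ends at which $z$ precedes $z'$. Each common edge has exactly one such end. So the disks contribute $\omega_\rho(z,z')$, and the rest of the plane contributes $\lambda(z,z')$, where $\lambda$ is the set of odd pairs. The total is even.

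(2) Expand, using $z(A)=z(e)$ and $z'(B)=z'(e)$.

(3) Draw $Q$ in a disk and the other edges as chords of the complementary disk of the sphere. By (2), two chords interleave exactly if $\omega_\rho(z_e,z_f)=1$.

(4) Let $N$ be the matrix of disjoint pairs of edges of $K_5$. It is alternating and its rows are triangles, so it is a sum of matrices $z\wedge z'$ with cycles $z,z'$. Hence $\sum_{\{e,f\}\in N}\lambda(P_e,P_f)$ depends only on $\omega_\rho$, and we may assume that $\lambda$ comes from a drawing. The sum is then $1$, because in every drawing of $K_5$ the number of crossings between disjoint edges is odd \cite{tut}.
\end{proof}

\subsection{Linked Sets}
A \emph{measure} $\mu$ on a graph is a multiset of at most $2m$ vertices, called \emph{terminals}. For $q\ge1$, it is \emph{$q$-linked} if $\min(\mu(U),\mu(V\setminus U))\le q|\delta(U)|$ for all $U$. For $S\subseteq V(G)$, let $\beta_S$ consist of the ends in $S$ of the edges of $\delta(S)$. The set $S$ is \emph{$q$-linked} if $\beta_S$ is $q$-linked in $G[S]$. If $G$ is connected, then so is every such $G[S]$. We just say \emph{linked} if $q\lesssim1$.

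\begin{theo}[Leighton, Rao \cite{lr}]\label{theo:lr}
Let $\mu$ be a measure with $d$ terminals. The following can be done in polynomial time.
\begin{enumerate}
\item Find a set $U$ showing that $\mu$ is not $q$-linked, or correctly report that $\mu$ is $O(q\Lambda)$-linked.
\item If $\mu$ is $q$-linked, compute for all terminals $x,y$ an explicit distribution on $x$--$y$ paths such that, for independent uniform $x,y$, every edge is used with probability at most $M/d$, where $1\le M=O(q\Lambda)$.
\end{enumerate}
\end{theo}

\begin{theo}[Gomory, Hu \cite{gh}]
For a connected graph $H$ one can compute in polynomial time a tree on $V(H)$ such that, for every tree edge $uv$, its two sides form a minimum $u$--$v$ cut of $H$.
\end{theo}

\begin{lem}\label{lem:trans}
Let $S$ be partitioned into $a_i$-linked sets $S_i$, for $0\le i\le t$. Suppose that, after contracting each $S_i$, there is a flow in which one unit enters through every edge of $\delta(S)$ and travels inside $S$ to $S_0$, and in which every edge of $\delta(S_i)$ carries at most $c_i\ge1$ units. Then $S$ is $(\max_ia_ic_i)$-linked.
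\end{lem}

\begin{proof}
Let $U\subseteq S$. Of the two sides $S_i\cap U$ and $S_i\setminus U$, take one with at most half of $\beta_{S_i}$ and call its terminals the \emph{minority ends}. There are at most $a_i\,e(S_i\cap U,S_i\setminus U)$ of them. By symmetry, assume that the minority side of $S_0$ is $S_0\cap U$. Every flow path that enters $S$ in $U$ passes a minority end, or an edge between $U$ and $S\setminus U$ that joins two parts. Hence $\beta_S(U)\le(\max_ia_ic_i)\,e(U,S\setminus U)$.
\end{proof}

\subsection{Routers}
A \emph{router} for a measure is a rooted subtree $T$ containing all terminals. We also view it as a matrix: the row $T_g$ is the set of terminals whose path to the root uses the edge $g$.

\begin{lem}\label{lem:router}
For a linked measure on a connected graph $H$ one can sample in polynomial time a router $T$ such that $\Ex\|T_g\|\lesssim1$ for every edge $g$, and $\Ex\|T^*\lambda\|\lesssim\|\lambda\|$ for every $\lambda$ that represents the form of some rotation system of $H$.
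\end{lem}

\begin{proof}
A \emph{sample} is a pair of independent uniform terminals together with a random path between them, as in Theorem~\ref{theo:lr}(2). We first construct a random root $r$ and a walk between $r$ and each terminal. Let $c(g)$ be the number of times these walks use $g$.

\medskip\noindent
\emph{Case 1: Two independent samples have a common vertex with probability less than $1/30$.}
Let $r$ be a uniform terminal and use the random paths to $r$. Then $\Ex c(g)\le M$. In this case every admissible $\lambda$ is large. Indeed, choose five independent uniform terminals and join them by ten random paths. Disjoint edges of $K_5$ receive independent samples, and there are $15$ such pairs. So Lemma~\ref{lem:form}(4) applies with probability at least $1/2$. Hence $1/2\le30\|\lambda\|(M/d)^2$, and every router satisfies $\|T^*\lambda\|\le d^2\lesssim\|\lambda\|$.

\medskip\noindent
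\emph{Case 2: The probability is at least $1/30$.}
Call two samples \emph{adjacent} if they meet. As long as possible, discard a sample whose remaining neighbors have total probability less than $1/120$. This discards adjacent ordered pairs of total probability at most $1/60$. Let $\nu$ be the law of two independent samples, conditioned on being adjacent and not discarded. It is symmetric, and its marginal and conditional laws are at most $120$ times the law of a sample. Fix a common vertex $v(P,P')=v(P',P)$ for every adjacent pair.

Draw $(P_0,P_1)$ from $\nu$ and let $r:=v(P_0,P_1)$. Let $t:=\lceil\log_2d\rceil+1$ and $k_j:=2^{t-j}$. For every terminal $x$ independently, perform the following steps $j=1,\ldots,t$. Draw $k_j$ independent neighbors of $P_j$ from the conditional law. Sort them together with $P_{j-1}$ by the position of $v(P_j,\cdot)$ on $P_j$, breaking ties at random. Let $P_{j+1}$ be the cyclic successor of $P_{j-1}$, and walk along $P_j$ from $v(P_{j-1},P_j)$ to $v(P_j,P_{j+1})$. In two final steps, follow $P_{t+1}$ to its first terminal $y$, and then a random $y$--$x$ path.

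Suppose that $(P_{j-1},P_j)$ has law $\nu$. Given $P_j$, the $k_j+1$ sorted samples are independent and identically distributed, and the rank of $P_{j-1}$ is uniform given the sorted list. So $(P_j,P_{j+1})$ has law $\nu$ too. Moreover, a given edge of $P_j$ is traversed for at most two ranks. Thus step $j$ uses $g$ with probability $O(M/(dk_j))$. Conditioned on $(P_0,P_1)$, it uses $g$ with probability $O(k_jM/d)$: for $j\ge2$ because $P_j$ is one of $2k_j$ samples, and for $j=1$ because $k_1\ge d$.

Let $c_j$ count the walks that use $g$ in step $j$. Given $(P_0,P_1)$, it is a sum of independent indicators. Its conditional mean $s_j$ satisfies $s_j=O(k_jM)$ and $\Ex s_j=O(M/k_j)$. Hence $\Ex c_j^2\le\Ex(s_j^2+s_j)=O(M^2)$. Since $k_t=1$, the two final steps have conditional mean $O(M)$. Altogether, $\Ex c(g)^2\lesssim1$.

\medskip
In both cases, direct the walks towards $r$ and cancel directed cycles. This leaves an acyclic flow $f\le c$. Every vertex with outgoing flow independently picks an outgoing edge, with probability proportional to its flow. Let $W_x$ be the path from the terminal $x$ to $r$ along the picked edges, and let $T$ be the union of these paths. With $p_x(g):=\Pr(g\in W_x\mid f)$ we have $\sum_xp_x(g)=f(g)$, which proves the first claim.

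If the entry $\{x,y\}$ of $T_g\wedge T_h$ is $1$, then, possibly after exchanging $x$ and $y$, we have $g\in W_x$ and $h\in W_y$, and at least one of $g,h$ does not lie on both paths. Given $W_x$, the path $W_y$ behaves like an independent walk until it meets $W_x$, and follows $W_x$ afterwards. So $\Pr(g\in W_x,\,h\in W_y\setminus W_x\mid f)\le p_x(g)p_y(h)$, and symmetrically. Summing up, $\Ex\|T_g\wedge T_h\|\le2\,\Ex[c(g)c(h)]$. In Case 2 this is $\lesssim1$ by the Cauchy--Schwarz inequality.
\end{proof}

We apply the lemma as follows. Let $S_1,\ldots,S_t$ be disjoint vertex sets of $H$. In each $H[S_i]$ we independently sample a router, whose terminals are either $\beta_{S_i}$ or all edge ends in $S_i$. We contract the routers, and in the first case we delete the resulting loops. Every cycle $z$ of the new graph extends uniquely, by router edges, to a cycle $\Phi z$ of $H$. We call $\Phi$ the \emph{lift}. Its row $\Phi_g$ is a unit vector for a surviving edge and zero for a deleted edge. For a router edge it is obtained from $T_g$ by mapping each end to its edge, or to zero if that edge is contracted.

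\begin{cor}\label{cor:lift}
If the terminals are linked in each $H[S_i]$, then $\Ex\|\Phi_g\|\lesssim1$. If, moreover, $\lambda$ is alternating and its restriction to each $E(S_i)$ represents the form of a rotation system, then $\Ex\|\Phi^*\lambda\|\lesssim\|\lambda\|$.
\end{cor}

\begin{proof}
The pairs of $\lambda$ inside one $E(S_i)$ are covered by the lemma. For every other pair, the two rows are independent.
\end{proof}

\section{The Algorithm}
Theorems~\ref{theo:odd} and~\ref{theo:approx} both follow from the next theorem.

\begin{theo}\label{theo:main}
There is a randomized polynomial time algorithm that, given a connected loop-free graph $G$, computes a function $\operatorname{cost}$ on the rotation systems of $G$ with the following properties.
\begin{enumerate}
\item Given $\rho$, a drawing with rotation system $\rho$ and at most $\operatorname{cost}(\rho)$ crossings can be computed in polynomial time.
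\item If $\lambda$ represents $\omega_\rho$, then $\Ex\operatorname{cost}(\rho)\lesssim\|\lambda\|$.
\item Given a constraint system, one can compute a weighted list of linear equations over $\F$, each in the orientations of at most two reversible nodes, such that for admissible $\rho$, $\operatorname{cost}(\rho)$ is the weight of the violated equations.
\end{enumerate}
\end{theo}

We may assume that $G=(V,E)$ has a vertex $v_0$ of degree $1$, since a pendant edge changes neither the cycles nor the number of crossings needed. Phase I decomposes $G$ without looking at $\rho$. Phase II assembles a drawing along the decomposition.

\subsection*{Phase I}
We begin with a variant of the usual well-linked decompositions (cf.\ \cite{rae}).

\begin{lem}\label{lem:split}
There is an $a=O(\Lambda^2)$ such that every set $C$ with $|C|\ge2$ can be partitioned in polynomial time into $a$-linked sets of size at most $|C|/2$. Moreover, we obtain a linked measure $\mu_C$ on $G$ such that the set $F(C)$ of edges between the parts satisfies, for all $U\subseteq V$,
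\[
\deg_{F(C)}(U)\le6\big(|\delta(U)|+\mu_C(U)+\beta_C(U)\big).
\]
\end{lem}

\begin{proof}
We maintain $F_0\subseteq E(C)$ such that all components of $G[C]-F_0$ have size at most $|C|/2$, starting with $F_0=E(C)$. Suppose that Theorem~\ref{theo:lr}(1) finds a cut showing that $\deg_{F_0}$ is not $3$-linked in $G[C]$, and let $U$ be its smaller side. Then $|F_0\cap E(U)|>e(U,C\setminus U)$, so exchanging $F_0\cap E(U)$ for the edges of the cut decreases $|F_0|$. In the end, $\mu_C:=\deg_{F_0}$ is linked.

Now we partition each component $K$ of $G[C]-F_0$, starting with a single part. Let $F_1$ be the set of edges between its parts. We use the potential $\sum_Sf(|\delta(S)|)$, summed over the parts, where $f(x):=x(\Lambda+\log_2x)$ and $f(0):=0$. On $\{0,\ldots,m\}$, the increments of $f$ lie between $\Lambda$ and $3\Lambda$, and $f(x)\le2\Lambda x$. There are two moves.

If Theorem~\ref{theo:lr}(1) finds in a part a cut of $w$ edges whose sides have $x\le y$ outgoing edges, with $x>12\Lambda w$, we split the part. As $f(x+y)\ge f(x)+f(y)+x$, the potential drops by at least $x-6\Lambda w\ge1/2$.

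If some $U\subseteq K$ has $\deg_{F_1}(U)>5|\delta(U)|$, which a minimum cut computation detects, we make $U$ a part and remove it from the other parts. The old parts lose at least $\deg_{F_1}(U)$ outgoing ends and gain at most $|\delta(U)|$. So the potential drops by at least $\Lambda\deg_{F_1}(U)-5\Lambda|\delta(U)|\ge\Lambda$.

After polynomially many moves, all parts are $O(\Lambda^2)$-linked and $\deg_{F_1}(U\cap K)\le5|\delta(U\cap K)|$ for all $U$. It remains to note that $\sum_K|\delta(U\cap K)|\le|\delta(U)|+\mu_C(U)+\beta_C(U)$.
\end{proof}

The pieces of our decomposition will be drawn by means of the next lemma. Its first step is a partition into expanders in the spirit of \cite{ot}. For a spanning tree $Q$, let the matrix $Z_Q$ have the fundamental cycles as its columns.

\begin{lem}\label{lem:tree}
Let $J$ be a connected graph with at least two vertices, and let $k,q\lesssim1$ be integers. Suppose we are given $q$-linked measures $\mu_1,\ldots,\mu_k$ with $\vol(U)\le q\big(|\delta(U)|+\sum_i\mu_i(U)\big)$ for all $U$. Then one can sample in polynomial time a spanning tree $Q$ such that every edge lies in $\lesssim1$ fundamental cycles in expectation, and $\Ex\|Z_Q^*\lambda\|\lesssim\|\lambda\|$ whenever $\lambda$ represents the form of a rotation system of $J$.
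\end{lem}

\begin{proof}
To a partition into possibly empty classes $S_1,\ldots,S_k$ we assign the potential
\[
2kq\sum_{i<j}e(S_i,S_j)-\sum_i\mu_i(S_i).
\]
Let $U\subseteq S_j$ with $\mu_j(U)\le\mu_j(S_j\setminus U)$, and let $w:=e(U,S_j\setminus U)$. Then $\mu_j(U)\le q|\delta(U)|$. If moving $U$ to another class does not decrease the potential, then for all $i\ne j$,
\[
2kq\,e(U,S_i)+\mu_i(U)\le2kq\,w+\mu_j(U).
\]
Summing gives $|\delta(U)|\le kw+|\delta(U)|/2$. Hence $|\delta(U)|\le2kw$ and $\mu_i(U)\le4kqw$ for all $i$, so $\vol(U)\le6k^2q^2w$. Thus local search with Theorem~\ref{theo:lr}(1) yields a partition in which the edge ends in $S_j$ are linked in $J[S_j]$, for every $j$.

We contract a router for these ends in each class. At most $k$ vertices remain. We group the non-loop edges into bundles of parallel edges and take a spanning tree of bundles of maximum total size. From each of its bundles we independently pick a uniform edge. The routers and the picked edges form $Q$.

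We have $Z_Q=\Phi\Phi'$, where $\Phi$ is the lift, and $\Phi'$ is the matrix of fundamental cycles in the contracted graph. Whether an edge is picked is independent of the routers. The fundamental cut of a tree bundle of size $p$ has at most $k^2p$ edges. So $\|\Phi'_g\|\le k^2p$ if $g$ is picked from this bundle, and $\|\Phi'_g\|=1$ if $g$ is not picked. Two such events are independent or disjoint. Hence, given the routers, $\Ex\|\Phi'_g\|\le1+k^2$ and $\Ex[\|\Phi'_g\|\|\Phi'_h\|]\le(1+k^2)^2$ for $g\ne h$. Now apply Corollary~\ref{cor:lift}.
\end{proof}

A \emph{region} is a partition $(L,Y,R)$ of $V$ with $Y,R\ne\emptyset$. We usually refer to it just by $Y$. It is a \emph{ring} if $L\ne\emptyset$. One should think of $Y$ as an annulus, with $L$ inside and $R$ outside. We arrange regions in a rooted tree. The \emph{torso} $J_Y$ of an inner node is obtained from $G$ by contracting $L$, $R$, and the middle set $Y'$ of each child.

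\begin{lem}\label{lem:regions}
One can compute in polynomial time a tree of regions of depth $O(\Lambda^2)$ with root $(\emptyset,V\setminus\{v_0\},\{v_0\})$, in which the middle sets of the children of $Y$ partition $Y$, the leaves have $L=\emptyset$ and $|Y|=1$, and the following holds.
\begin{enumerate}
\item For every inner node, $L$, $Y$, and $R$ are linked.
\item Every torso satisfies the hypothesis of Lemma~\ref{lem:tree}.
\item If a ring $(L',Y',R')$ is a child of $(L,Y,R)$, then $L\subseteq L'$ and $R\subseteq R'$, and $L',R'$ are unions of vertices of $J_Y$.
\item The rings can be partitioned into \emph{chains} $(L_i,Y_i,R_i)_i$ with $L_i\cup Y_i\subseteq L_{i+1}$, such that every vertex belongs to $\bigcup_i(L_i\cup Y_i)$ for only $O(\Lambda^2)$ chains.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D:=\lceil\log_2|V|\rceil^2$, $\kappa:=4D+1$, and $b_j:=4a(1+1/D)^j$. Then $b_j\le11a$ for $j\le D$.

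The inner nodes come in \emph{families}. A family starts with a region $(\emptyset,X,V\setminus X)$; let $N:=|X|$. Every member $(L,Y,R)$ at depth $j$ of the whole tree will satisfy two invariants.
\begin{itemize}
\item We have $L\cup Y\subseteq X$, and $L=\emptyset$ or $|L|>N/2$. The sets $L,R$ are $b_j$-linked, and $Y$ is $\kappa a$-linked.
\item $Y$ is partitioned into $a$-linked sets: a \emph{core} $C$ with $|C|\ge2$, and \emph{atoms}. Every atom has size at most $N/2$ and a $b_j$-linked complement. Every edge between two of these sets lies in $F(C')$ for the core $C'$ of an ancestor in the family.
\end{itemize}
The first member has core $X$ and no atoms. The root qualifies because only one edge leaves it.

To find the children of $Y$, split $C$ by Lemma~\ref{lem:split}. Contract its parts, the atoms, $L$, and $R$. Take a Gomory--Hu tree of the resulting graph, rooted at $R$, and identify its subtrees with subsets of $V$. By Menger's theorem and Lemma~\ref{lem:trans}, each side of a tree edge is $b_j$-linked, and it is $a$-linked if it contains neither $L$ nor $R$.

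The \emph{spine} consists of $R$ and the tree vertices whose subtree has size greater than $N/2$. It is a path, and it ends in $L$ if $L\ne\emptyset$. The subtrees hanging off the spine satisfy the conditions on atoms.

Every spine vertex $v$ that is a part of $C$ with at least two vertices yields a new member of the family, with core $v$. Let $t$ be the complement of the subtree of $v$, and let $W$ be the set of subtrees hanging off the spine at $v$. If $v$ is the last spine vertex, the new member is $(\emptyset,V\setminus t,t)$, with atoms $W$.

Otherwise let $s$ be the subtree of the next spine vertex, and contract $s$, $t$, and each member of $W$. By a minimum cut computation, partition $\{v\}\cup W$ into $S\ni v$ and $Z$ so as to minimize $\kappa\,e(S,Z)+e(S,\{s,t\})$. The new member is $(s\cup Z,S,t)$, with atoms $S\cap W$. A maximum flow saturates this cut, so $S$ is $\kappa a$-linked by Lemma~\ref{lem:trans}.

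We must show that $s\cup Z$ is $b_{j+1}$-linked. For $U\subseteq Z$, let $x,y,u,w$ be the numbers of edges from $U$ to $S$, $t$, $s$, and $Z\setminus U$, respectively. The choice of $S$ gives $\kappa x\le\kappa w+u+y$. Since $\delta(t)$ is a minimum cut between $v$ and its parent, $y\le u+w+x$. Therefore $(\kappa-1)x\le(\kappa+1)w+2u$, and
\[
x+y\le u+w+2x\le(1+1/D)\,u+4w .
\]
By the max-flow min-cut theorem, the edges from $Z$ to $S\cup t$ can be routed through $Z$ to $s$, with load at most $1+1/D$ on the edges at $s$ and at most $4$ on the others. Lemma~\ref{lem:trans} gives the bound $\max((1+1/D)b_j,4a)=b_{j+1}$.

What remains of $Y$ consists of hanging subtrees and of spine vertices that are atoms or singletons. Each of these sets $X'$ gives a child $(\emptyset,X',V\setminus X')$. It is a leaf if $|X'|=1$ and starts a new family otherwise.

Within a family the core halves at every step, and from one family to the next $N$ halves. So the depth is at most $D$, which proves (1). Property (3) holds by construction.

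For (2), every edge of $J_Y$ is incident with $L$ or $R$, or it lies in $F(C')$ for one of the $O(\Lambda)$ cores $C'$ of $Y$ and its ancestors in the family. We take the measures $\mu_{C'}$ and $\beta_{C'}$, which remain linked under contraction, and the two measures formed by the edge ends at $L$ and at $R$. Lemma~\ref{lem:split} gives the required inequality.

For (4), the rings of one family at one depth form a chain. Indeed, if $Y_1$ and $Y_2$ are siblings in the family and $Y_1$ comes from the lower spine vertex, then $L_1\cup Y_1\subseteq L_2$. This passes to their descendants in the family, because $L$ only grows and $L\cup Y$ only shrinks. Every vertex lies in $X$ for $O(\Lambda)$ families, and each family has $O(\Lambda)$ depths.
\end{proof}

\subsection*{Phase II}
For a region $(L,Y,R)$, let $A_Y$ be the set of edges between $Y$ and $L$, let $B_Y$ be the set of edges between $Y$ and $R$, and let $\Theta_Y$ be the set of edges between $L$ and $R$. For every inner node we make the following independent random choices:
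\begin{itemize}
\item a router $T^Y$ for $\beta_Y$ in $G[Y]$;
\item a spanning tree $Q_Y$ of $J_Y$, by Lemma~\ref{lem:tree};
\item uniform edges $a_0\in A_Y$ and $b_0\in B_Y$. If one of the two sets is empty, we let $a_0=b_0$ be any edge of the other.
\end{itemize}
Now let $\rho$ be a rotation system. Contracting $T^Y$ and deleting the loops gives a cyclic order $\pi_Y$ on $\delta(Y)$. We list $A_Y$ in this order, starting just after $b_0$. Then we list $B_Y$, starting just after $a_0$. The concatenation of the two lists is a cyclic order $\sigma_Y$. For a leaf $Y=\{v\}$ we let $\pi_Y=\sigma_Y=\rho(v)$.

If $Y$ is a ring, we add a new edge between $L$ and $R$, the \emph{spoke}. It reserves a passage through the annulus. We equip $J_Y$, with or without the spoke, with the following rotation system. A child $Y'$ receives $\sigma_{Y'}$. The vertex $L$ receives the reversed list of $A_Y$, followed by the spoke and $\Theta_Y$ in some fixed order. The vertex $R$ receives the reversed list of $B_Y$, followed by these same edges in the opposite order.

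Every cycle has the same parity on $A_Y$, on $B_Y$, and on the edges between $L$ and $R$. As in Lemma~\ref{lem:form}(2), the terms of the form that belong to $L$, $R$, and these edges add up to $\ip{z,z'}$ for the reverse of $\sigma_Y$. Undoing the reversal cancels the terms of $\delta(Y)$. So the form of the torso is
\begin{equation}\label{eq:torso}
\omega_Y(z,z')=\ip{z,z'}_{\sigma_Y}+\sum_{Y'}\ip{z,z'}_{\sigma_{Y'}}+\sum_{e\in E(J_Y)\cap E(Y)}z(e)z'(e),
\end{equation}
where $Y'$ ranges over the children of $Y$.

At every ring child $Y'$ we further add a loop, whose ends lie in the two gaps between the lists of $A_{Y'}$ and $B_{Y'}$. Consider the $Q_Y$-drawing of the resulting graph. Let
\begin{itemize}
\item $x_Y$ be the number of crossings among the edges of $J_Y$;
\item $y_Y$ be the number of edges of $J_Y$ that cross the spoke;
\item $t_{Y'}$ be the number of edges of $J_Y$ that cross the loop at $Y'$.
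\end{itemize}
Two loops do not cross, as they are disjoint cycles. An edge $e$ crosses the loop at $Y'$ exactly if $z_e(A_{Y'})=1$. So $t_{Y'}$ depends only on $Q_Y$. Since $A_{Y'}\cup\Theta_{Y'}$ is a cut of $J_Y$, every such $z_e$ meets $\Theta_{Y'}$. By \eqref{eq:torso}, the form vanishes whenever one argument consists of edges between $L$ and $R$. So an edge that crosses the spoke crosses every edge of $\Theta_Y$. We obtain
\begin{equation}\label{eq:spoke}
\Ex\,t_{Y'}\lesssim|\Theta_{Y'}|,\qquad|\Theta_Y|\,y_Y\le x_Y .
\end{equation}

Let $I_Y$ be obtained from $G$ by contracting $L$ and $R$, deleting $\Theta_Y$, and adding the spoke if $Y$ is a ring. It has the cyclic orders of $\rho$ on $Y$ and the above orders at $L$ and $R$. For the root, $I_Y=G$. We draw the graphs $I_Y$ bottom-up on the sphere. For a leaf there is a drawing without crossings.

For an inner node, we take the above drawing, delete $\Theta_Y$, and substitute the children. If $Y'$ is not a ring, we remove a small disk around $R'$ from the drawing of $I_{Y'}$ and put the rest in place of the vertex $Y'$. If $Y'$ is a ring, we remove a thin neighborhood of the spoke and its two endpoints. What remains is again a disk. Its boundary meets the list of $A_{Y'}$, the strands that crossed the spoke, the list of $B_{Y'}$, and the same strands in reverse order. We put this disk in place of the vertex $Y'$ and reconnect the strands in parallel along the loop.

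Let $s_Y$ be the number of crossings on the spoke in the drawing of $I_Y$, and let $c_Y$ be the number of other crossings. Then
\[
c_Y\le x_Y+\sum_{Y'}c_{Y'}+\sum_{\text{rings }Y'}t_{Y'}s_{Y'},\qquad s_Y\le y_Y+\sum_{\text{rings }Y'}s_{Y'} .
\]
For a ring $Y$, let $w_Y$ be the sum of $t_Z$ over $Y$ and those ancestors $Z$ for which the whole tree path from $Z$ to $Y$ consists of rings. Solving the recurrences proves Theorem~\ref{theo:main}(1) for
\[
\operatorname{cost}(\rho):=\sum_Yx_Y+\sum_{\text{rings }Y}w_Yy_Y .
\]
For the regions $Z$ in $w_Y$ we have $\Theta_Z\subseteq\Theta_Y$ by Lemma~\ref{lem:regions}(3). Moreover, $w_Y$ depends only on the spanning trees of proper ancestors of $Y$, so it is independent of $y_Y$. Thus \eqref{eq:spoke} gives
\begin{equation}\label{eq:cost}
\Ex\operatorname{cost}(\rho)\lesssim\sum_Y\Ex\,x_Y .
\end{equation}

\subsection*{Counting the Crossings}
Fix a matrix $\lambda$ representing $\omega_\rho$. We give each edge $g$ the \emph{length} $\ell(g):=\|\lambda_g\|$, so that $\ell(E)=2\|\lambda\|$. Let $\ell_Y:=\ell(E(Y)\cup\delta(Y))$. Since the tree of regions has depth $O(\Lambda^2)$, we have $\sum_Y\ell_Y\lesssim\|\lambda\|$.

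For a ring $Y$ and $a,a'\in A_Y$, let $\dist_Y(a,a')$ be the distance in $G[L]$ between the ends of $a$ and $a'$. Many rings may share the same $L$-paths. Nevertheless these distances are small in total, because every ring provides shortcuts for the later rings of its chain. The argument resembles the analysis of greedy spanners \cite{alt}.

\begin{lem}\label{lem:dist}
Summing over the rings with $A_Y\ne\emptyset$,
\[
\sum_Y\frac1{|A_Y|}\sum_{a,a'\in A_Y}\dist_Y(a,a')\lesssim\|\lambda\| .
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:regions}(4) it suffices to bound the sum over one chain by $\lesssim\ell_0$, where $\ell_0$ is the total length of the edges inside $\bigcup_i(L_i\cup Y_i)$. Write $A_i$ and $\dist_i$ for the data of the $i$th ring. Let $M\lesssim1$ be a common bound in Theorem~\ref{theo:lr}(2) for the ends of $A_i$ in $G[L_i]$ and in $G[Y_i]$.

Some vertex $c_i\in Y_i$ has total distance at most $M\ell(E(Y_i))$, in $G[Y_i]$, from the ends of $A_i$. Let $h(a)$ be $\ell(a)$ plus the distance from the end of $a$ to $c_i$. Then $\sum_i\sum_{a\in A_i}h(a)\lesssim\ell_0$.

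All distances are integers bounded by $m^2$. So it suffices to show, for every power of two $r\ge1$, that
\[
\sum_i\frac{r}{|A_i|}\,\big|\{(a,a')\mid\dist_i(a,a')\ge r\}\big|\lesssim\ell_0 .
\]
Let $\varepsilon:=r/(40\Lambda)$. Pairs containing an edge $a$ with $h(a)>\varepsilon$ contribute at most $80\Lambda\sum_ah(a)$, so from now on we consider only edges with $h(a)\le\varepsilon$. Call two edges of $A_i$ \emph{far} if their distance is at least $r/2$. Let $d_i$ be the minimum, over $a$, of the number of edges far from $a$. Every pair at distance at least $r$ has a member that is far from the minimizing edge. So ring $i$ contributes at most $2rd_i$. It remains to show, for every power of two $d\ge1$, that $\lesssim\ell_0/(rd)$ rings have $d\le d_i<2d$.

For each such $i$ and each $a$, choose a set $W(i,a)$ of $d$ edges far from $a$. Let every member of this set spread one unit of demand evenly over $d$ edges far from it. No edge receives more than one unit. Routing through a uniform intermediate terminal realizes the demand in $G[L_i]$ with congestion $2M$. Each flow path has length at least $\varepsilon$. Hence the edges of $G[L_i]$ with an end at distance less than $\varepsilon$ from $W(i,a)$ have total length at least $d\varepsilon/(2M)$. There are at most $m$ such edge sets. By sampling edges in proportion to their length, we find $\lesssim\ell_0/(rd)$ edges that hit all of them. We mark their endpoints.

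For each $i$ under consideration, some $a\in A_i$ is within distance $\varepsilon$ of a marked vertex $u_i$, and some $a'\in W(i,a)$ is within distance $\varepsilon$ of a marked vertex $u_i'$. The distance between $u_i$ and $u_i'$ is at least $r/2-2\varepsilon$ in $G[L_i]$, and at most $4\varepsilon$ in $G[L_i\cup Y_i]$. Consider the multigraph with the edges $u_iu_i'$ on the marked vertices. If it has a circuit of length $t$, the edge of largest index shows that $r/2-2\varepsilon\le4\varepsilon(t-1)$, so $t\ge5\Lambda$. A graph of minimum degree $3$ on at most $m+1$ vertices has a shorter circuit. Hence our multigraph has at most twice as many edges as vertices.
\end{proof}

Next we bound the price of passing from $\pi_Y$ to $\sigma_Y$. Let $\iota_Y$ be the set of pairs $\{a,b\}$ with $a\in A_Y\setminus\{a_0\}$ and $b\in B_Y\setminus\{b_0\}$ such that $\{a,a_0\}$ and $\{b,b_0\}$ interleave in $\pi_Y$. For a leaf, $\iota_Y:=0$.

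\begin{lem}\label{lem:iota}
For all even $x,y\subseteq\delta(Y)$ we have $\ip{x,y}_{\sigma_Y}+\ip{x,y}_{\pi_Y}=\iota_Y(x,y)$. Moreover, $\sum_Y\Ex\|\iota_Y\|\lesssim\|\lambda\|$.
\end{lem}

\begin{proof}
If $A_Y$ or $B_Y$ is empty, then $\sigma_Y=\pi_Y$ and $\iota_Y=0$. Otherwise the pairs $\{a,a_0\}$, $\{b,b_0\}$, and $\{a_0,b_0\}$ form a basis of the even sets. The two orders agree on $A_Y\cup\{b_0\}$ and on $B_Y\cup\{a_0\}$, and $\{a,a_0\}$ never interleaves $\{b,b_0\}$ in $\sigma_Y$. So the identity holds on the basis.

Let $z_a=z_a^{\rm in}+z_a^{\rm out}$, where $z_a^{\rm in}$ is the path in $T^Y$ between $a$ and $a_0$, and $z_a^{\rm out}$ consists of $a$, $a_0$, and a shortest path between them in $G[L]$. Define $z_b$ in the same way, but with an independent random path in $G[R]$, given by Theorem~\ref{theo:lr}(2) for the ends of $B_Y$. The cycles $z_a$ and $z_b$ meet only in $T^Y$. By Lemma~\ref{lem:form}(2),
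\[
\iota_Y(a,b)=\omega_\rho(z_a,z_b)=\lambda(z_a^{\rm out},z_b)+\lambda(z_a^{\rm in},z_b^{\rm out})+\lambda(z_a^{\rm in},z_b^{\rm in}).
\]
We count the pairs $(a,b)$ for which each term is $1$. Since $b_0$ is uniform, every edge lies in $\lesssim1$ of the cycles $z_b$ in expectation. The same holds for the paths $z_a^{\rm in}$.

The $z_b$ are independent of $a_0$. So the first term contributes $\lesssim\Ex\sum_a\ell(z_a^{\rm out})$. This is at most $2\ell_Y$ plus the summand of $Y$ in Lemma~\ref{lem:dist}. The $z_a^{\rm in}$ lie in $E(Y)$ and are independent of the $z_b^{\rm out}$, so the second term contributes $\lesssim\ell_Y$. The third term equals $N(a+a_0,b+b_0)$, where $N:=(T^Y)^*(\lambda|_{E(Y)})$. It contributes at most $4\,\Ex\|N\|\lesssim\ell_Y$, by Lemma~\ref{lem:router}.
\end{proof}

The following lemma is the reason why the losses of different levels do not multiply.

\begin{lem}\label{lem:local}
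For every inner node, $\Ex\,x_Y\lesssim\ell_Y+\Ex\|\iota_Y\|+\sum_{Y'}\Ex\|\iota_{Y'}\|$.
\end{lem}

\begin{proof}
Let $G_Y$ be obtained from $G$ by contracting $L$ and $R$. For the sake of the analysis, sample new independent routers in $L$ and $R$. Let $\Phi$ be the resulting lift from $G_Y$ to $G$. Let $\Phi'z$ be the cycle that agrees with $\Phi z$ outside $E(Y)$ and uses only edges of $T^Y$ inside. In $\omega_\rho(\Phi z,\Phi z')+\omega_\rho(\Phi'z,\Phi'z')$, all terms outside $Y$ cancel. So the matrix $\lambda_Y:=\Phi^*\lambda+\Phi'^*\lambda$ satisfies, on the cycles of $G_Y$,
\begin{equation}\label{eq:local}
\lambda_Y(z,z')=\sum_{v\in Y}\ip{z,z'}_{\rho(v)}+\sum_{e\in E(Y)}z(e)z'(e)+\ip{z,z'}_{\pi_Y}.
\end{equation}
\emph{A pair of $\lambda$ without an edge in $E(Y)$ contributes nothing to $\lambda_Y$.} A pair with $g\in E(Y)$ and $h\notin E(Y)$ contributes $(\Phi_g+\Phi'_g)\wedge\Phi_h$, whose two factors are independent. The pairs inside $E(Y)$ are covered by Lemma~\ref{lem:router}. Hence $\Ex\|\lambda_Y\|\lesssim\ell_Y$. Note also that $\lambda_Y$ and $\lambda$ agree on $E(Y)\times E(Y)$.

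Let $\Psi$ be the lift from $J_Y$ to $G_Y$ through the routers of the children. It is independent of $\lambda_Y$, so $\Ex\|\Psi^*\lambda_Y\|\lesssim\ell_Y$ by Corollary~\ref{cor:lift}. By \eqref{eq:local} and Lemma~\ref{lem:form}(2), $\Psi^*\lambda_Y$ computes the right-hand side of \eqref{eq:torso} with every $\sigma$ replaced by $\pi$. By Lemma~\ref{lem:iota}, the matrix
\[
\lambda':=\Psi^*\lambda_Y+\iota_Y+\sum_{Y'}\iota_{Y'}
\]
therefore represents $\omega_Y$. Finally, $x_Y=\|Z_{Q_Y}^*\lambda'\|$, and $Q_Y$ is independent of $\lambda'$. Lemma~\ref{lem:tree} completes the proof.
\end{proof}

Summing over $Y$ and using \eqref{eq:cost} and Lemma~\ref{lem:iota}, we obtain Theorem~\ref{theo:main}(2).

\subsection*{Choosing the Orientations}
To prove Theorem~\ref{theo:main}(3), recall that the weights $w_Y$ do not depend on $\rho$. So $\operatorname{cost}(\rho)$ is a weighted sum of values $\omega_Y(z_e,z_f)$, for distinct fundamental cycles $z_e,z_f$ of a torso with its spoke.

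We expand every vertex of the torso into a tree, as follows. In each router, replace the vertices by their constraint trees. The order $\sigma_{Y'}$ is obtained by contracting two copies of $T^{Y'}$. The first keeps the ends of $A_{Y'}$ and has an extra end just after $b_0$, attached by a fixed node. The second keeps the ends of $B_{Y'}$ and has an extra end just after $a_0$. The two extra ends are joined. The orders at $L$ and $R$ are obtained from the mirror images of the corresponding copies of $T^Y$; here each extra end leads to a fixed node that carries the spoke and $\Theta_Y$. A leaf is expanded into its constraint tree.

Every node of the expanded torso is now fixed, or it is a copy of a node of the constraint system. The form is unchanged, and $z_e,z_f$ are fundamental cycles of the expanded spanning tree. Reversing a node changes $\omega_Y(z_e,z_f)$ by the number of common edges of $z_e$ and $z_f$ at that node. These common edges form a path, so the number is odd for at most two nodes. This proves Theorem~\ref{theo:main}.

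\begin{proof}[Proof of Theorem~\ref{theo:approx}]
We treat the components separately. Let $\rho^*$ be the rotation system of an optimal admissible drawing, with $k$ crossings. By Lemma~\ref{lem:form}(1) and Theorem~\ref{theo:main}(2), $\operatorname{cost}(\rho^*)\lesssim k$ with probability at least $1/2$. The minimum weight of violated equations in a system of two-variable equations over $\F$ with $N$ variables can be approximated within $O(\sqrt{\log N})$ in randomized polynomial time \cite{acmm}; one-variable equations are accommodated by a reference variable. This yields an admissible $\rho$ with $\operatorname{cost}(\rho)\lesssim k$, and we draw it.

For a weighted graph of maximum degree $3$, replace each edge of weight $w$ by $w$ parallel edges. At each endpoint, group them under a fixed node, with opposite orders at the two endpoints. Join the at most three groups at a vertex by a reversible node. Every weighted drawing gives an admissible drawing of the same cost. Conversely, keeping a random edge from each group gives a weighted drawing whose expected cost is at most the number of crossings.
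\end{proof}

\subsection*{Removing the Dependence on the Size}
It remains to replace $\log m$ by $\log k$. We contract even edges, as Pelsmajer, Schaefer, and \v{S}tefankovi\v{c} do in \cite{pss07}.

\begin{proof}[Proof of Theorem~\ref{theo:odd}]
Let $G$ be connected, possibly with loops, and let $\lambda$ represent $\omega_\rho$, with $\|\lambda\|\le k$. By induction on the number of edges, we construct a drawing with rotation system $\rho$ and at most $\|\lambda\|\log^c(4k)$ crossings, in which all edges with a zero row in $\lambda$ are uncrossed. By Lemma~\ref{lem:form}(1), this suffices.

If no row is zero, then $G$ has at most $2k$ edges. We subdivide the loops and run the algorithm of Theorem~\ref{theo:main} until the bound is met. Otherwise, let $e$ have a zero row.

If $e$ is not a loop, we contract it. The remaining matrix represents the new form. We draw the smaller graph and restore $e$ without crossings.

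If $e$ is a loop at $v$, write $\rho(v)=(e,A,e,B)$. For every cycle $z$ avoiding $e$ we have $z(A)=\omega_\rho(e,z)=\lambda(e,z)=0$. Delete $e$ and split $v$ into two vertices with the orders $A$ and $B$. No path joins them, since it would give a cycle with $z(A)=1$. So we obtain two components, whose forms are represented by disjoint parts of $\lambda$. We draw each of them with the former position of $e$ on the outer face. Then we identify the two copies of $v$ and draw $e$ around the first component.
\end{proof}

\section{Hardness of Approximation}
For a graph $H$, let $\operatorname{uncut}(H)$ be the least number of monochromatic edges in a $2$-coloring of its vertices.

\begin{theo}[OpenAI \cite{oai}]\label{theo:oai}
For every fixed $C>1$, it is NP-hard to approximate $\operatorname{uncut}(H)$ within the factor $C$, even for simple unweighted graphs.
\end{theo}

Our reduction adapts an idea that Buchin et al.\ \cite{buc} used for tanglegrams: a light edge has to cross a heavy path exactly if a constraint is violated.

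\begin{proof}[Proof of Theorem~\ref{theo:hard}]
Let $H$ have the vertices $1,\ldots,n$ and $m$ edges. We may assume that $H$ is not bipartite. For each $i$ we take a copy of the cube graph, called \emph{block} $i$, and fix one of its faces. We subdivide the first side of this face by a vertex $s_i$ and the third side by a vertex $t_i$. For every edge $ij$ of $H$ with $i<j$, we subdivide the second side of block $i$ and the fourth side of block $j$, and connect the two new vertices by a \emph{light} edge of weight $1$. We add the \emph{joints} $t_is_{i+1}$, with indices modulo $n$, and give them weight $m^2$. All edges of blocks have weight $m^3$. The resulting graph $G$ has maximum degree $3$. We claim that
\[
m^2\operatorname{uncut}(H)\le\crn(G)\le m^2(\operatorname{uncut}(H)+1)\le2m^2\operatorname{uncut}(H).
\]

For the upper bound, draw the blocks and joints as a planar necklace, reflecting each block according to an optimal coloring. A light edge has its ends on different sides of the necklace exactly if it comes from a monochromatic edge. In that case we let it cross one joint. Two light edges need to cross at most once on each side, which costs at most $m^2$ in total.

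For the lower bound, consider a drawing of cost $c$. If $c\ge m^3$, any coloring has at most $c/m^2$ monochromatic edges. Otherwise no edge of a block is crossed, and no two joints cross. The cube is $3$-connected, so the chosen face is the only face of block $i$ incident with both $s_i$ and $t_i$. The rest of the necklace is connected and attached at both vertices, so it lies in that face. Thus the blocks occupy disjoint closed disks, bounded by the cycles of the chosen faces. The joints and light edges avoid the interiors of these disks.

Connect $s_i$ to $t_i$ by an arc inside its disk. These arcs and the joints form a simple closed curve, which separates the second side of each block from its fourth side. Color $i$ according to whether its second side lies inside the curve. The light edge of a monochromatic edge crosses the curve, and hence a joint. So at most $c/m^2$ edges are monochromatic.

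The weighted case now follows from Theorem~\ref{theo:oai}. Replacing each edge of weight $w$ by $w$ paths of length two gives a simple graph with the same crossing number. Indeed, the paths can be drawn in parallel, and conversely we can keep a random path for each edge.
\end{proof}

\section{Conclusions}
The crossing number, the pair crossing number, and the odd crossing number agree up to a polylogarithmic factor, and parity information can be turned into a drawing efficiently. For weighted graphs of maximum degree $3$, a polylogarithmic approximation is possible, whereas a constant factor is not unless $\mathrm P=\mathrm{NP}$.

The main question left open is whether all graphs admit a polylogarithmic approximation. By Theorem~\ref{theo:main}, this is only a matter of finding a good rotation system. The obstacle is a pair of vertices joined by many weakly connected branches. Their order has to be chosen consistently at both vertices, and we do not know how to express this choice by independent reversals.

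\end{document}
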